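# Rohlin-type invariants and gauge theory for families of 4-spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two invariants of Rohlin type attached to a smooth family of 4-spheres over $S^{4m-5}$. The first is the Eells–Kuiper–Brumfiel invariant of the homotopy sphere determined by the family. The second is a signature defect, which records a topological Pontryagin class. We prove that both vanish, by computing them from the moduli space of charge one $SU(2)$ instantons and comparing that space with its $SU(3)$ counterpart. In particular, no exotic 7-sphere comes from diffeomorphisms of the 4-disc, and Morlet's description of $B\mathrm{Diff}_\partial(D^n)$ fails rationally for $n=4$.

## 1 Introduction

Let $E\to S^k$, $k\ge 3$, be a smooth bundle with fiber $S^4$ and structure group $\mathrm{Diff}_\partial(D^4)$, acting on one hemisphere and fixing the other. We call $E$ a *family of 4-spheres*. By the Alexander trick, $E$ is topologically trivial. As a smooth manifold it is $(S^k\times S^4)\,\#\,\Sigma_E$ for a homotopy sphere $\Sigma_E$, and $E\mapsto\Sigma_E$ is the *Gromoll map*
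$$\pi_{k-1}\mathrm{Diff}_\partial(D^4)\longrightarrow\Theta_{k+4}.$$

When $k=4m-5$, signatures give two invariants of $E$. The first is Brumfiel's invariant $\rho(\Sigma_E)$, one eighth of the signature of a suitable spin manifold bounding $\Sigma_E$, taken modulo the order of $bP_{4m}$. The same definition gives Rohlin's invariant in dimension three and the Eells–Kuiper invariant in dimension seven.

The second invariant, $\delta(E)\in\mathbb Q$, is a signature defect. It is a non-zero multiple of the $m$-th Pontryagin class of a topological $\mathbb R^4$-bundle over $S^{4m}$ determined by $E$. Both invariants are described in Section 3.

**Theorem 1.1.** *Let $E\to S^k$ be a family of 4-spheres, $k\ge3$. Then $\Sigma_E$ bounds a spin manifold. If $k=4m-5$, then*
$$\rho(\Sigma_E)=0\qquad\text{and}\qquad\delta(E)=0 .$$

**Corollary 1.2.** *The image of the Gromoll map of $\mathrm{Diff}_\partial(D^4)$ meets each $bP_{4m}$ trivially, and contains no sphere with non-zero $\alpha$-invariant. The Gromoll maps to $\Theta_7$ and $\Theta_{11}$ are zero. The total space of every smooth $S^4$-bundle over $S^3$ is diffeomorphic to $S^3\times S^4$.*

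**Corollary 1.3.** *The Morlet map $B\mathrm{Diff}_\partial(D^4)\to\Omega^4(\mathrm{Top}(4)/O(4))$ is not surjective on $\pi_3\otimes\mathbb Q$.*

In all other dimensions the Morlet map is an equivalence onto a path component [KS].

The proof uses the parametrized moduli space $\mathcal M$ of charge one $SU(2)$ instantons, which by Donaldson's collar theorem is a manifold with boundary $E$. Its relative characteristic numbers are linear combinations of two unknowns: a Donaldson-type number $u^m[\mathcal M]$, and the integral $\theta(E)$ of a Bismut–Cheeger eta form. The second unknown controls $\delta(E)$. We establish this in Sections 4, 5 and 6.

To determine the unknowns, we regard $\mathcal M$ as the reducible part of the $SU(3)$ moduli space. No sequence of irreducible $SU(3)$ instantons of charge one can bubble, so the link of $\mathcal M$ is null-cobordant. This forces the Segre numbers of the normal deformation complex to vanish, and two of those numbers suffice to show that both unknowns are zero. This is done in Sections 7 and 8.

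Ruberman and Saveliev [RS1, RS2] have pursued the principle, modeled on Casson's theorem, that Rohlin-type invariants are computed by instanton moduli spaces. For homology 4-tori they identify a sum of Rohlin invariants, modulo 2, with a count of flat connections. Theorem 1.1 carries that principle over to families. Our separation of tangential and normal deformations along a stratum with extra symmetry follows [RS1, Section 7]. The use of a larger moduli space as a cobordism is due to Pidstrigach–Tyurin [PT] and Feehan–Leness [FL], in the setting of non-abelian monopoles. Gauge theory for families of 4-manifolds goes back to Ruberman [Ru]; see [Ko] for a survey and [KPT] for recent work on diffeomorphisms of $S^4$.

The theorem is special to dimension four. Every exotic 7-sphere comes from $\pi_1\mathrm{Diff}_\partial(D^5)$, by Cerf [Ce], and none comes from $D^3$, by Hatcher [Ha]. For $D^4$, Weiss [We1] excluded the generator of $\Theta_7$; see the appendix of [CSS]. As far as we know, the image had not been determined. Spheres with non-zero $\alpha$-invariant do come from $D^6$ [CSS], and the analogues of $\delta$ are non-zero on disc bundles in even dimensions at least six [We2, KR]. Watanabe [Wa] showed that $\mathrm{Diff}_\partial(D^4)$ has non-trivial rational homotopy, and Lin and Xie [LX] showed that his invariants depend only on formal smooth structures. Our theorem does not decide whether Kervaire spheres, or spin boundaries in the cokernel of $J$, come from $D^4$.

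## 2 Algebraic topology of families of 4-spheres

The invariants we study are secondary, so we first trivialize the homotopy-theoretic data of a family.

Write $B=S^k$ and $\pi:E\to B$, and let $T$ be the vertical tangent bundle. Fix $b_0\in B$, identify $E_{b_0}$ with $S^4$, and let $\infty$ be an interior point of the fixed hemisphere. Then $E$ is obtained from $E^\circ=E_{b_0}\cup(B\times\infty)$ by attaching one cell of dimension $k+4$.

Approximate the Alexander trivialization by a smooth map $\phi:E\to S^4$ which is the identity on $E_{b_0}$, is the projection near $B\times\infty$, and has $\phi^{-1}(\infty)=B\times\infty$. We write $\omega$ for the positive generator of $H^4(S^4)$ and for its pull-backs.

A *framing* of $E$ is an isomorphism $\hat\phi:T\to\phi^*TS^4$ which equals $d\phi$ over $E^\circ$. Once a vertical metric is chosen, we deform $\hat\phi$ to an isometry. Together with the standard stable trivializations of $TB$ and $TS^4$, a framing stably trivializes $TE$.

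Regard $Z=E\times_BE$ as a bundle over $E$ by the first projection, with fibers $Z_y$. Consider maps $Z\to S^4\times S^4$ of the form
$$(y,z)\mapsto(\phi(y),H_y(z)),\qquad H_y(y)=\phi(y).$$
A homotopy through such maps will be called *diagonal*. One such map is $\phi\times\phi$. A smooth one is a *collapse map* if $y$ is the only preimage of $\phi(y)$ under $H_y$, and the derivative of $H_y$ at $y$ is a positive multiple of $\hat\phi$. Zooming in at $y$ shows that any two collapse maps are diagonally homotopic. We call the framing *admissible* if they are diagonally homotopic to $\phi\times\phi$.

**Lemma 2.1.** *For some $d>0$, the pull-back of $E$ by a based map $S^k\to S^k$ of degree $d$ has an admissible framing.*

*Proof.* The obstruction to a framing lies in $\pi_{k+3}SO(4)$. Given a framing, the maps above are the sections of a bundle over $E$ with fiber $\Omega^4S^4$. For $y\in E^\circ$, the restriction of $\phi$ to $Z_y$ already satisfies the conditions for a collapse map. Hence the only obstruction to admissibility lies in $\pi_{k+8}S^4$. Both groups are finite, and pulling back multiplies each obstruction by the degree. ∎

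Let the framing be admissible, and let $\Phi$ be a collapse map. The framing identifies the vertical tangent bundle of $Z$ with the pull-back, by $\phi\times\phi$, of that of $S^4\times S^4\to S^4$. A diagonal homotopy transports this to an identification with the pull-back by $\Phi$, which is still $\hat\phi$ along the diagonal. On a tubular neighborhood of the diagonal where $\Phi$ is a fiberwise embedding, we may therefore take the identification to be $d\Phi$.

## 3 The Rohlin-type invariants

In this section $k=4m-5$. We define the two invariants, and then express the second one by an eta form.

### 3.1 Definition of the invariants

We use the following theorem of Brumfiel [Br]; the case $m=2$ is due to Eells and Kuiper [EK]. Every homotopy sphere $\Sigma$ of dimension $4m-1$ bounds a spin manifold $W$ whose decomposable Pontryagin numbers vanish. The residue
$$\rho(\Sigma)=\tfrac18\operatorname{sign}W \pmod{|bP_{4m}|}$$
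is independent of $W$, and $\rho$ is a homomorphism which is injective on $bP_{4m}$.

The groups $\pi_jBO(4)$ are finite for $j>4$, so the Morlet map assigns to $E$ an element
$$\mathfrak m(E)\in\pi_{k+4}(\mathrm{Top}(4)/O(4))\otimes\mathbb Q\;\cong\;\pi_{4m}B\mathrm{Top}(4)\otimes\mathbb Q .$$
We define $\delta(E)=\langle L_m,\mathfrak m(E)\rangle$, where $L_m$ is the topological Hirzebruch class. This is additive in $E$.

**Lemma 3.1.** *If $E$ is framed and bounds a compact oriented manifold $W$, then $L_m[W,\partial W]-\operatorname{sign}W=\pm\,\delta(E)$.*

*Proof.* Glue $D^{k+1}\times S^4$ to $W$ by the Alexander trivialization. The resulting closed topological manifold has signature $\operatorname{sign}W$, and its $L$-number is the sum of the relative $L$-numbers of the two pieces. On the boundary of $D^{k+1}\times S^4$, the given framing differs from the standard one by a map $E/E^\circ=S^{k+4}\to\mathrm{Top}(4)$. This map compares $\hat\phi$ with the microbundle derivative of the trivialization, and so it represents $\pm\mathfrak m(E)$. ∎

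### 3.2 Eta forms

Let $Y\to S$ be an oriented smooth $S^4$-bundle and $\xi\to Y$ a Hermitian bundle. A *geometry* consists of a vertical metric, a horizontal distribution, and a unitary connection $A$ on $\xi$. It defines a connection on the vertical tangent bundle, and a family of twisted Dirac operators
$$D=(d_A^*,\sqrt2\,d_A^+):\Omega^1(\xi)\longrightarrow\Omega^0(\xi)\oplus\Omega^2_+(\xi).$$
The index form of this family is $\int_{Y/S}\Theta\,\mathrm{ch}(\xi)$, where
$$\Theta=-2-\tfrac12e-\tfrac16p_1+\cdots$$
is a power series in the vertical Euler and Pontryagin forms. For $TS^4$ we have $\Theta=-2-\omega$.

We use the following form of the theorem of Bismut and Cheeger; see [BC], [BGV, Chapters 9, 10], and, for finite rank modifications, [MP] and [FrL, Section 7]. Modify $D$ by a smooth family of finite rank smoothing operators, after adding a trivial bundle $\mathbb C^\ell$ to its domain, so that the kernel has constant rank. Put $\mathcal K=\ker-\operatorname{coker}-\,\mathbb C^\ell$, with the projected connection. Then there is an odd form $\eta$ on $S$ with
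$$d\eta=\int_{Y/S}\Theta\,\mathrm{ch}(\xi)-\mathrm{ch}(\mathcal K).\tag{3.1}$$
The form $\eta$ is natural under pull-back, additive, and invariant under unitary equivalence of Bismut superconnections. Twisting $\xi$ by a bundle $\zeta$ from the base multiplies it by $\mathrm{ch}(\zeta)$.

If some $\varepsilon>0$ is never an eigenvalue of $D^*D$, we may take the modification which sets $D$ equal to zero on the eigenspaces below $\varepsilon$. We call these the *small eigenspaces* of $D^*D$ and $DD^*$.

The heat kernel construction behind (3.1) is local along the fibers. It therefore applies equally to a disjoint union of two families whose geometries are identified over an open set, with a connection that mixes the two twisting bundles on a compact part of that set. Such an operator is still locally a twisted Dirac operator. Bunke [Bu] uses this device for $\eta$-invariants.

### 3.3 The signature defect and the eta form

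Let $E$ be framed, and let $\nabla^0$ be the pull-back to $T$ of the Levi-Civita connection of $S^4$. Choose a geometry on $E\to B$ with $\xi$ trivial of rank one. The kernel of $D$ is zero and its cokernel consists of the constants, so there is an eta form $\eta_E$. Put
$$\tilde\eta=\eta_E-\int_{([0,1]\times E)/B}\Theta,\qquad \theta(E)=\int_B\tilde\eta,$$
where the connection on the cylinder runs from $\nabla^0$ to the geometric one. By (3.1), the form $\tilde\eta$ is closed and its class is independent of the geometry.

**Proposition 3.2.** *If $\theta(E)=0$ for both orientations of the fibers, then $\delta(E)=0$.*

*Proof.* By Lemma 3.1 and the signature theorem of [APS], any Riemannian metric on $E$ satisfies
$$\pm\delta(E)=\eta_{\rm sign}(E)-\int_{[0,1]\times E}L_m ,$$
where the connection runs from the flat one given by the framing to the Levi-Civita connection. Take a submersion metric over the round sphere $B$, with fibers of constant volume, and let the base expand.

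The integral converges to the corresponding integral for a path from $\nabla^0$ to the geometric connection on $T$ [BC, Section 4]. The round spheres $B$ and $S^4$ contribute nothing. Indeed, the Pontryagin forms of the linear path from the trivial to the Levi-Civita connection on $TS^n\oplus\mathbb R$ are $O(n+1)$-invariant, and hence zero.

By Dai's theorem [Da], $\eta_{\rm sign}(E)$ converges to $c_m$ times the integral over $B$ of the eta form of the vertical signature operator, plus two correction terms. Here $c_m$ is the constant relating $L_m$ to the degree $4m$ part of the index density of that operator. One correction comes from the differentials of the Leray spectral sequence, which vanish. The other is an $\eta$-invariant of $B$ with coefficients in the vertical harmonic forms. It vanishes because these form two trivial line bundles of opposite parity.

Finally, the vertical signature operator is the sum of $D^*$ and the operator $D$ for the opposite orientation. Thus $\delta(E)$ is a linear combination of the two values of $\theta(E)$. ∎

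## 4 The instanton moduli space

In this section $k\ge3$ is arbitrary. We construct a spin manifold with boundary $E$.

### 4.1 The collar

For $n=2,3$, let $\mathcal B_n\to B$ be the space of gauge equivalence classes of connections, of Sobolev class $L^2_l$ with $l\ge3$, on $SU(n)$-bundles with $c_2=1$ over the fibers of $E$. All line bundles over $S^4$ are trivial, so all points of $\mathcal B_2$ are irreducible.

By the parametrized form of the Freed–Uhlenbeck theorem [FU], [DK, Section 4.3], we can choose a vertical metric $g$ for which the set $\mathcal M^\circ\subset\mathcal B_2$ of anti-self-dual (ASD) connections is cut out transversally. We can also arrange that $b_0$ is a regular value of $\mathcal M^\circ\to B$. The dimension of $\mathcal M^\circ$ is $k+5$.

**Theorem 4.1** (Donaldson [Do], see also [FU, Chapters 8, 9]). *The center $y$ and the scale $\lambda$ identify an open subset of $\mathcal M^\circ$, having compact complement, with $E\times(0,\lambda_0)$. Let $x$ denote normal coordinates at $y$. As $\lambda\to0$, the instanton with center $y$ and scale $\lambda$, written in the coordinates $x/\lambda$, converges up to gauge on compact sets to the standard instanton, uniformly in $y$.*

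The theorem is stated there for a single metric; its proof applies with uniform constants to a compact family of metrics. The center and scale are defined implicitly by prescribing the value of $\int\beta(|x|/\lambda)\,|F_A|^2$, for a cut-off function $\beta$, and requiring its $y$-derivative to vanish. In the coordinates $x/\lambda$, their derivatives in a direction $a$ are therefore given by integrals over a fixed compact set. After integration by parts, these depend continuously on $F_A$ and $a$ in $L^2$.

For small $\lambda$, let $\mathcal M$ be the complement of $E\times(0,\lambda)$ in $\mathcal M^\circ$. It is a compact manifold with boundary $E$. We write $E_{\mathcal M}$ for the pull-back of $E$ to $\mathcal M$, so that $E_{\partial\mathcal M}=Z$.

### 4.2 The universal bundle

There is a universal $SO(3)$-bundle over the pull-back of $E$ to $\mathcal B_2$. Since $B$ is stably parallelizable, the real index bundle of $D$ twisted by it restricts on $\mathcal M$ to the stable tangent bundle.

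**Lemma 4.2.** *The universal bundle lifts to an $SU(2)$-bundle $\mathbb E$, and the above index bundle is orientable and spin. In particular, $\mathcal M$ is a spin manifold.*

*Proof.* It suffices to pull back to a connected 2-complex $F$. As $B$ is 2-connected, the family becomes $F\times S^4$. The universal bundle lifts to a $U(2)$-bundle with $c_1$ pulled back from $F$ and $c_2=\omega$. The Wu formula gives $c_1\,\omega=Sq^2\omega=0$ modulo 2. Hence $c_1$ is even, and $\mathbb E$ exists.

The bundle $\mathbb E$ is trivial on $F\times\infty$. Since $KO^{-5}$ and $KO^{-6}$ of a point vanish, the group $KO(F\times S^4,F\times\infty)=KO^{-4}(F)$ is detected on one fiber. So $\operatorname{ad}\mathbb E$ is stably pulled back from $S^4$, and its index bundle over $F$ is stably trivial. ∎

We orient $\mathcal M$ by an orientation of the index bundle over $\mathcal B_2$.

## 5 Concentrated instantons

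From now until Section 8 we assume that $k=4m-5$ and that $E$ has an admissible framing. We compare the instantons in $\partial\mathcal M$ with an explicit family, using metrics in which they have unit size.

### 5.1 The grafted family

Fix a small $r_0>0$. Let $r$ be a positive function on $Z_y-\{y\}$, smooth in $y$, which equals $|x|$ for $|x|\le r_0$ and is at least $r_0$ elsewhere. Using a cut-off function, choose a path $g_s$ of metrics on $Z_y$, each Euclidean up to $O(|x|^2)$, such that $g_0=g$ and $g_1$ is Euclidean for $|x|\le r_0$. Put
$$t=\frac{\lambda}{r},\qquad \hat g_s=\Big(\frac{2\lambda}{\lambda^2+r^2}\Big)^2g_s .$$

Send $x$ to the point of $S^4$ whose stereographic coordinate, centered at $\phi(y)$, is $\hat\phi(x)/\lambda$. For the metric $\hat g_1$, this is an isometry from $U_y=\{t\ge\lambda^{2/3}\}$ onto the complement of a small cap about $-\phi(y)$. Extend it to a collapse map $\Phi$ taking the rest of $Z_y$ into that cap, and let $U\subset Z$ be the union of the $U_y$. We also write $t$ for the corresponding function on $S^4\times S^4$, which vanishes on the antidiagonal.

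Let $V$ be the asymptotically Euclidean manifold $(Z_y-\{y\},\,r^{-4}g_s)$. On the region $t\le1$, the metric $\hat g_s$ is $\lambda^2$ times the metric of $V$, times the factor $4(1+t^2)^{-2}$. This factor is bounded above and below and has bounded gradient, uniformly in $\lambda$.

Let $(\mathbb S,A_0)$ be the standard instanton on the round sphere, and let $\mathbb S_\infty$ be its pull-back by the antipodal map. Then $c_2(\mathbb S_\infty)=-\omega$. Near the antidiagonal, radial parallel transport identifies $\mathrm{pr}_2^*\mathbb S$ with $\mathrm{pr}_1^*\mathbb S_\infty$. Interpolate to obtain a connection $A_\lambda$ on $\mathrm{pr}_2^*\mathbb S$ which is $\mathrm{pr}_2^*A_0$ for $t\ge2\lambda^{1/3}$, and is the connection of $\mathrm{pr}_1^*\mathbb S_\infty$ for $t\le\lambda^{1/3}$.

The *grafted geometry* on $Z$ consists of the metric $\hat g_1$, the pull-back by $\Phi$ of $A_\lambda$, and a horizontal distribution which over $U$ corresponds to the product distribution on $Z_0=E\times S^4$. We denote the pulled-back connection by $A_\lambda$ as well. All norms below are taken in the metrics $\hat g_s$.

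**Lemma 5.1.** *Let $A_i$ be charge one $SU(n)$ instantons on the fibers $Z_{y_i}$. Suppose that $\lambda_i\to0$ and that, in the coordinates $x/\lambda_i$, they converge on compact sets to the sum of $A_0$ and a trivial connection. Then, for some $q>4$ and suitable bundle isomorphisms, $A_i-A_{\lambda_i}\to0$ in $L^q$, and the difference of the curvatures tends to zero in $L^2$.*

*Proof.* By the disc theorem, there is a diffeomorphism $V\to\mathbb R^4$ given by the inverted normal coordinates outside a compact set. It can be chosen locally uniformly in $y$. Rescaling it, we extend $\Phi|_{U_{y_i}}$ to diffeomorphisms $Z_{y_i}\to S^4$ which are uniformly bi-Lipschitz. Transplanted to the round sphere, $A_i$ satisfies $F^+=\mu_iF^-$, where $\mu_i:\Lambda^-\to\Lambda^+$ has norm at most a constant $c<1$.

We now argue as in Donaldson and Sullivan [DS]. On $S^4$ we have $\|d^+a\|_2=\|d^-a\|_2$. The Riesz–Thorin theorem therefore gives a $p\in(2,4)$, depending only on $c$, such that
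$$\|a\|_{L^p_1}\le C\big(\|d^*a\|_p+\|d^+a-\mu_id^-a\|_p\big).$$
The limit carries all the energy, so the energy of $A_i$ on a fixed small ball about $t=0$ is as small as we wish. Put $A_i$ in Uhlenbeck's Coulomb gauge on this ball [Uh], and apply the estimate to $\beta A_i$ for a cut-off function $\beta$. The quadratic term is absorbed because $\|A_i\|_4$ is small. We obtain a uniform $L^p$ bound on the curvature over all of $S^4$.

By Uhlenbeck's compactness theorem, the connections converge up to gauge weakly in $L^p_1$, and hence strongly in $L^q$ for some $q>4$. The limit is the sum of $A_0$ and a trivial connection. The curvatures converge weakly and their $L^2$ norms converge, so they converge strongly in $L^2$. Since $A_\lambda\to A_0$ in the same sense, the lemma follows. ∎

### 5.2 The spectral gap

Let $R$ be a sum of copies of the trivial, standard and adjoint representations of $SU(2)$, and let $D_0$ be the operator on the round sphere twisted by $R(\mathbb S)$. By the Weitzenböck argument of [AHS] and the index theorem:

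- for the standard representation, $D_0$ is invertible;
- for the adjoint representation, $D_0$ is surjective with 5-dimensional kernel;
- for the trivial representation, $D_0$ is injective and its cokernel consists of the constants.

Multiply the elements of $\ker D_0$ and $\ker D_0^*$ by a cut-off function which is $0$ for $t\le2\lambda^{1/3}$ and $1$ for $t\ge3\lambda^{1/3}$. Transplanted to $Z_y$, they form the two *test spaces*.

**Lemma 5.2.** *There is an $\varepsilon>0$ with the following property. Let $D$ be the operator on $Z_y$ defined by $\hat g_s$ and $R(A_\lambda)$, plus a term $\alpha$ of order zero. If $\lambda$ and $\|\alpha\|_4$ are small enough, then $\varepsilon$ is not an eigenvalue of $D^*D$ or $DD^*$. As these quantities tend to zero, the distance from the small eigenspaces to the test spaces tends to zero.*

*The same holds for the direct sum of such an operator and its counterpart on the round sphere, with $\alpha$ allowed to mix the two summands over $U_y$.*

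*Proof.* For a compactly supported 1-form on $V$, the Weitzenböck formula reads
$$\|\nabla a\|_2^2=\|Da\|_2^2-\int\mathrm{Ric}(a,a).$$
The completion under $\|\nabla a\|_2$ embeds in $L^4$, and $\mathrm{Ric}\in L^2$, so the last term is a compact quadratic form. Hence
$$\|\nabla a\|_2+\|a\|_4\le C\|Da\|_2,$$
unless $V$ carries a non-zero closed and coclosed 1-form in $L^4$. Such a form is $df$ with $f$ harmonic. Since $df\in L^4$, the oscillation of $f$ tends to zero on a sequence of large spheres, and $f$ is constant by the maximum principle. So the estimate holds. It is scale invariant, and uniform over the compact set of parameters $(y,s)$.

Cut off near $t=1$, and combine this estimate with the usual elliptic estimate on $t\ge\frac12$. The connection form of $A_\lambda$ is bounded on $t\le1$, and $\alpha$ can be absorbed. We get
$$\|\nabla a\|_2+\|a\|_4\le C(\|Da\|_2+\|a\|_2)\tag{5.1}$$
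on $Z_y$, uniformly in all parameters.

We claim that $\|Da\|_2\ge c\,\|a\|_2$, for a fixed $c>0$, whenever $a$ is orthogonal to the test space. Otherwise there is a sequence of such forms with $\|a_i\|_2=1$ and $\|Da_i\|_2\to0$, along which $\lambda$ and $\|\alpha\|_4$ tend to zero. By (5.1), no $L^2$ mass concentrates at $t=0$. A subsequence then converges to a non-zero $L^4$ solution of $D_0a=0$ on the punctured sphere. The singularity is removable and $a$ is orthogonal to $\ker D_0$, a contradiction.

On the other hand, the norms of $D$ and $D^*$ on the test spaces tend to zero. This proves the assertions about $D^*D$, with $\varepsilon=c^2/2$. The non-zero spectra of $D^*D$ and $DD^*$ agree, and $D$ has the same index as $D_0$, so the assertions about $DD^*$ follow. The proof for a direct sum is identical. ∎

Orthogonal projection from the test spaces thus identifies the small eigenspaces with bundles pulled back by $\phi$ from $S^4$. We always use these identifications.

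### 5.3 Two consequences

Let $R$ be the standard or the adjoint representation. For the latter, we trivialize the bundle $\ker D_0$ over $S^4$ by the derivative of center and scale, which identifies it with the complexification of $TS^4\oplus\mathbb R=\mathbb R^5$.

**Proposition 5.3.** *For small $\lambda$, the geometry on $R(\mathbb E)$ over $E_{\partial\mathcal M}=Z$ can be deformed to the grafted geometry, with $D$ surjective throughout. For the standard representation, $D$ is invertible throughout. For the adjoint representation, the deformation carries the trivialization of $\ker D$ given by the collar and the framing to one homotopic to that given by the test space.*

*Proof.* By Theorem 4.1 and Lemma 5.1, on each fiber there is an isomorphism from the grafted bundle to $\mathbb E$ under which the connections are $L^q$-close and the curvatures are $L^2$-close. It extends to nearby fibers. Two such isomorphisms differ by a gauge transformation whose covariant derivative is small in $L^q$. As $q>4$ and $A_0$ is irreducible, that gauge transformation is $C^0$-close to $\pm1$.

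The signs can be made consistent because $E$ is simply connected. We average the isomorphisms by a partition of unity on $E$, as quaternionic linear maps, and normalize. This gives one isomorphism over $Z$ with the same properties.

First change the metric conformally from $g$ to $\hat g_0$. The connections remain ASD, so the kernel and cokernel of $D$ remain the cohomology of the same deformation complex. Then pass from $\hat g_0$ to $\hat g_1$, and move the connections linearly to $A_\lambda$. Lemma 5.2 applies along this second path and gives the assertions on surjectivity and invertibility.

The trivialization given by the collar is the derivative of center and scale. By the remark after Theorem 4.1, after rescaling it converges to the same derivative on the round sphere. This proves the last assertion. ∎

**Proposition 5.4.** *The irreducible ASD connections have compact closure in $\mathcal B_3$.*

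*Proof.* Otherwise, by Uhlenbeck's theorem, some sequence $A_i$ of them bubbles, and all the energy goes into one charge one $SU(3)$ instanton on the round sphere. Every such instanton is the sum of an $SU(2)$ instanton and a trivial connection [AHS]. After adjusting centers and scales, Lemma 5.1 applies.

Apply Lemma 5.2 to the sum of the standard and the trivial representation. For large $i$ it gives $\|D_{A_i}a\|_2\ge c\,\|a\|_2$ for all 1-forms $a$ with values in the rank three bundle.

Let $\nu_i$ be the lowest eigenvalue of $d_{A_i}^*d_{A_i}$ on sections of that bundle, with eigensection $f_i$. Testing on the unit section of the trivial summand shows that $\nu_i\to0$. Put $a=d_{A_i}f_i$. Then $d_{A_i}^+a=F^+_{A_i}f_i=0$ and $d^*_{A_i}a=\nu_if_i$, so
$$\|D_{A_i}a\|_2^2=\nu_i\|a\|_2^2.$$
Hence $a=0$ for large $i$. Thus $f_i$ is parallel and $A_i$ is reducible, a contradiction. ∎

## 6 The characteristic numbers of the moduli space

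We now compute the index bundles over $\mathcal M$ relative to their trivializations on the boundary. The boundary term turns out to be a multiple of $\theta(E)$.

### 6.1 The boundary term

Let $Y$ be $Z$ or $Z_0$. Suppose that a bundle $\xi\to Y$ and the vertical tangent bundle are identified with pull-backs by a map $Y\to S^4\times S^4$. Suppose also that a geometry has small eigenspaces identified with pull-backs by $\phi$. We call the pulled-back connections *reference connections*, and put
$$\theta(Y,\xi)=\int_E\eta-\int_{[0,1]\times Y}\Theta\,\mathrm{ch}(\xi)+\int_{[0,1]\times E}\mathrm{ch}(\mathcal K).$$
On both cylinders the connections run from the reference connections to the geometric ones.

Characteristic forms of reference connections vanish in degrees above 8 on $Y$ and above 4 on $E$, whereas the cylinders have dimensions $4m+4\ge12$ and $4m\ge8$. By (3.1) and Stokes' theorem, $\theta(Y,\xi)$ is therefore unchanged by any deformation of the geometry which preserves the spectral gap. It is also unchanged by homotopies of the map to $S^4\times S^4$ and of the identifications.

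Let $R$ be the standard or adjoint representation, and put $n_R=1$ or $4$ respectively. Write $\xi$ and $\xi'$ for the pull-backs of $R(\mathrm{pr}_2^*\mathbb S)$ and $R(\mathrm{pr}_1^*\mathbb S_\infty)$, to $Z$ by $\Phi$ and to $Z_0$ by $\phi\times1$. As bundles with connection, they coincide where $t\le\lambda^{1/3}$. We use the grafted geometry on $Z$, and the identification of vertical tangent bundles from the end of Section 2.

**Lemma 6.1.** *For small $\lambda$, we have $\theta(Z,\xi)=n_R\,\theta(E)$.*

*Proof.* All the data on $Z_0$ are pulled back from a family over $S^4$, and $\dim E>4$. Hence $\theta(Z_0,\xi)=\theta(Z_0,\xi')=0$.

Next we show that
$$\theta(Z,\xi)+\theta(Z_0,\xi')=\theta(Z,\xi')+\theta(Z_0,\xi).\tag{6.1}$$
Let $\mathcal D_0$ and $\mathcal D_1$ be the direct sums of operators corresponding to the two sides. Identify $U\subset Z$ with its image in $Z_0$. Over the annular region $\lambda^{2/3}\le t\le\lambda^{1/3}$, both sums are twisted by two copies of the same bundle. Let $J$ be the rotation of these two copies through a right angle.

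Choose a logarithmic cut-off function $\vartheta(t)$ which increases from $0$ to $\pi/2$ across this region. The $L^4$ norm of its vertical derivative tends to zero with $\lambda$. The rotation $\exp(\vartheta J)$ extends to a unitary map between the two spaces of sections. It is the identity where $t\le\lambda^{2/3}$, and exchanges the summands, up to sign, where $t\ge\lambda^{1/3}$. It identifies the superconnection of $\mathcal D_1$ with that of $\mathcal D_0$ after $d\vartheta\,J$ is added to the connection. It also matches the test spaces.

Now add $s\,d\vartheta\,J$ to the connection, for $0\le s\le1$. By Lemma 5.2 the spectral gap persists along this path. The curvature on $[0,1]\times U$ changes by $ds\wedge d\vartheta\,J$. This commutes with the original curvature and has square zero, and $\operatorname{tr}J=0$. So the Chern character form does not change, and the index form has no $ds$ component. By (3.1), the sum of the first and third terms in the definition of $\theta$ is the same at both ends.

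The second terms vanish for $Z_0$. For $Z$ they vanish over $U$, where the reference and geometric connections agree, and outside $U$ they are the same for $\xi$ and $\xi'$. This proves (6.1), and hence $\theta(Z,\xi)=\theta(Z,\xi')$.

To compute $\theta(Z,\xi')$, move $\Phi$ to $\phi\times\phi$ by the diagonal homotopy. Then deform the geometry of $Z$ to the pull-back of one on $E\to B$. The kernel and cokernel have constant rank throughout, because $\xi'$ is pulled back from the base. For the same reason,
$$\theta(Z,\xi')=\int_E\phi^*\mathrm{ch}\,R(\mathbb S_\infty)\wedge\pi^*\tilde\eta=n_R\,\theta(E),$$
since $\mathrm{ch}_2R(\mathbb S_\infty)=n_R\,\omega$. ∎

### 6.2 The index formula

By Proposition 5.3, the index of $D$ twisted by $R(\mathbb E)$, minus its rank, defines a class $\operatorname{ind}_R\in K(\mathcal M,\partial\mathcal M)$. For the standard representation we denote this class by $N$. For the adjoint representation it is the complexified stable tangent bundle of $\mathcal M$, relative to the framing of $E$.

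The map $\phi$ identifies $E_{\mathcal M}$ with $\mathcal M\times S^4$ up to fiber homotopy. Over the boundary, Proposition 5.3 and the diagonal homotopy identify $\mathbb E$ with the pull-back of $\mathbb S$ from the factor $S^4$. Thus $\mathbb E$ descends to $(\mathcal M/\partial\mathcal M)\times S^4$, and
$$c_2(\mathbb E)=\omega+u,\qquad u\in H^4(\mathcal M,\partial\mathcal M).$$
We write $[\mathcal M]$ for the relative fundamental class.

**Proposition 6.2.** *Let $R$ be the standard or adjoint representation.*

(a) *Every decomposable Chern number of $\operatorname{ind}_R$, and every product of its Chern classes with a positive power of $u$, is a multiple of $u^m[\mathcal M]$. The Segre class $s_2(N)=c_1(N)^2-c_2(N)$ satisfies $s_2(N)\,u^{m-1}[\mathcal M]=\frac23\,u^m[\mathcal M]$.*

(b) *There are rational numbers $a_R$ such that*
$$\mathrm{ch}_{2m}(\operatorname{ind}_R)[\mathcal M]=a_R\,u^m[\mathcal M]\pm n_R\,\theta(E).$$

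*Proof.* In absolute cohomology, the Chern character of the index is
$$\int_{S^4}(-2-\omega)\,\mathrm{ch}\,R(\mathbb E),\tag{6.2}$$
which is a polynomial in $u$. For the standard representation, $\mathrm{ch}\,\mathbb E=2-c_2+\frac1{12}c_2^2-\cdots$, so this polynomial begins with $\frac23u$. A product of two relative classes depends only on the absolute image of either factor. Replacing the factors one at a time proves (a).

For (b), attach a collar to $\mathcal M$ carrying the deformation of Proposition 5.3, so that the geometry on the boundary is the grafted one. Choose a finite rank modification, vanishing near the boundary, which makes $D$ surjective everywhere. The left side of (b) is the integral over $\mathcal M$ of $\mathrm{ch}(\mathcal K)$, for a connection which is the reference connection on the boundary. By (3.1) and Stokes' theorem, this equals
$$\int_{E_{\mathcal M}}\Theta\,\mathrm{ch}\,R(\mathbb E)\;\pm\;\theta(Z,\xi).$$
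The integral is taken with connections equal to the reference connections on the boundary, and the sign compares the orientations of $\partial\mathcal M$ and $E$.

Take the reference connections to be pulled back by $\phi\times\phi$, and use $\nabla^0$ on the vertical tangent bundle over all of $E_{\mathcal M}$. The integral is then (6.2), evaluated on the fundamental class of $\mathcal M/\partial\mathcal M$. This is a multiple of $u^m[\mathcal M]$, and Lemma 6.1 completes the proof. ∎

## 7 The SU(3) instantons

In this section we obtain relations among the numbers just computed, by viewing $N$ as the normal deformation complex of $\mathcal M$ in the $SU(3)$ moduli space.

### 7.1 Blowing up the reducibles

A reducible point of $\mathcal B_3$ has the form $A\oplus(\det A)^{-1}$, where $A$ is an irreducible $U(2)$ connection. Its stabilizer modulo the center of $SU(3)$ is a circle. The normal slice to the reducible stratum consists of the off-diagonal 1-forms $\psi$ with $d_A^*\psi=0$, and the circle acts on it with weight one. In these coordinates the ASD equation is
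$$F_A^++(\psi\wedge\psi)^+=0,\qquad d_A^+\psi=0 .$$

We blow up this stratum, in the manner of Kronheimer and Mrowka [KM]. Replace $\psi$ by $\kappa\psi$, with $\kappa\ge0$ and $\|\psi\|_2=1$, and divide the second equation by $\kappa$. The result is a Hilbert manifold $\mathcal B^\sigma$ whose interior is the irreducible part of $\mathcal B_3$. Its boundary is connected, and is the bundle of complex projective spaces $\mathbb P(\ker d_A^*)$ over the reducible stratum. The equations define a smooth Fredholm section over $\mathcal B^\sigma$.

On the boundary the equations are $F_A^+=0$ and $d_A^+\psi=0$. The first makes $\det A$ flat, and hence trivial. It cuts out $\mathcal M^\circ$ transversally, because the abelian deformation complex on $S^4$ has no first or second cohomology. The second equation then says that $\psi$ lies in the kernel of $D$ twisted by $\mathbb E$.

**Lemma 7.1.** *The zero set of this section is compact, and its determinant line is orientable.*

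*Proof.* The operator $D$ twisted by $\mathbb E$ is invertible at all instantons of small scale, by Proposition 5.3. So the zeros on the boundary form a compact set lying over the interior of $\mathcal M$.

A sequence of zeros in the interior has a subsequence converging in $\mathcal B_3$, by Proposition 5.4. If the limit is reducible, the unit vectors $\psi_i$ satisfy $D_{A_i}\psi_i=0$ with $A_i$ convergent. A further subsequence then converges in $\mathcal B^\sigma$, by ellipticity.

Since $\pi_4SU(3)=0$, the gauge group is connected. As $B$ is simply connected, so is $\mathcal B^\sigma$, and orientability follows. ∎

### 7.2 The relations

Let $s(N)=1/c(N)$ be the total Segre class.

**Proposition 7.2.** *If $j\ge1$ and $j+2i=2m$, then $s_j(N)\,u^i\,[\mathcal M]=0$.*

*Proof.* A Fredholm section is proper near a compact zero set. Choose finitely many sections spanning the cokernels of its linearization, and of its restriction to the boundary, along the zero set. Adding a small generic linear combination of them gives a compact oriented manifold whose boundary $L$ lies in $\partial\mathcal B^\sigma$ and has dimension $4m-2$. Hence every rational cohomology class of $\mathcal B^\sigma$ vanishes on $L$.

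The homology class of $L$ in $\partial\mathcal B^\sigma$ may be computed from any finite dimensional reduction of the equations on the boundary. Choose a family of maps $\sigma:\mathbb C^\ell\to\Omega^2_+(\mathbb E)$ over $\mathcal M$, vanishing near $\partial\mathcal M$, such that $d_A^+-\sigma$ is surjective on $\ker d_A^*\oplus\mathbb C^\ell$. Its kernel is a bundle $\mathcal V$ of rank $\ell$, equal to $\mathbb C^\ell$ near $\partial\mathcal M$, and $N=\mathcal V-\mathbb C^\ell$.

The projection $\mathcal V\to\mathbb C^\ell$ is a section of $\mathcal O(1)^\ell$ over $\mathbb P(\mathcal V)$, with no zeros near $\partial\mathcal M$. The class of $L$ is its Euler class, localized at the zero set. The orientations agree up to one overall sign, because $\partial\mathcal B^\sigma$ is connected and the operator in the $\psi$ directions is complex linear. Put $h=c_1(\mathcal O(1))$. The projective bundle formula over $\mathcal M/\partial\mathcal M$ gives
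$$h^{j-1}u^i\,[L]=\pm\,s_j(N)\,u^i\,[\mathcal M].$$

It remains to show that $h$ and $u$ extend over $\mathcal B^\sigma$. The gauge group modulo its center acts freely after the blow-up, so there is a universal $PU(3)$-bundle over the pull-back of $E$ to $\mathcal B^\sigma$. Over the part of the boundary lying above $\mathcal M$, it is the projectivization of $(\mathbb E\otimes\mathcal O(1))\oplus\mathbb C$. Its rational Chern roots, normalized to have sum zero, are
$$\pm v+\tfrac13h\quad\text{and}\quad-\tfrac23h,\qquad\text{where } v^2=-(\omega+u).$$
Integrating over the fiber $S^4$, we find
$$\int\mathrm{ch}_3=-\tfrac13h,\qquad \tfrac12\int c_2^2=u-\tfrac13h^2 .$$
The left sides are defined on all of $\mathcal B^\sigma$. Therefore $h^{j-1}u^i[L]=0$. ∎

## 8 Proof of Theorem 1.1

Let $W$ be obtained from $\mathcal M$ by attaching a handle $D^{k+1}\times D^4$ along the product of $B$ with the fixed hemisphere. The surgery turns $E$ into $\Sigma_E$. The manifold $W$ is spin by Lemma 4.2, since the attaching sphere is simply connected. This proves the first assertion.

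Let $k=4m-5$, and suppose first that $E$ has an admissible framing. Proposition 7.2 with $j=2$, together with Proposition 6.2(a), gives
$$u^m[\mathcal M]=0 .$$
So all decomposable Chern numbers of $N$ and of $\operatorname{ind}_{\rm ad}$ vanish.

Modulo decomposables, $s_{2m}(N)$ is a non-zero multiple of $\mathrm{ch}_{2m}(N)$. Proposition 7.2 with $j=2m$, together with Proposition 6.2(b), now gives
$$\theta(E)=0 .$$
Applying Proposition 6.2(b) to the adjoint representation, we conclude that all relative Pontryagin numbers of $\mathcal M$ vanish.

The same argument applies with the orientation of the fibers reversed. Therefore $\delta(E)=0$ by Proposition 3.2, and then $\operatorname{sign}\mathcal M=0$ by Lemma 3.1. The framing extends over the trace of the surgery, whose intersection form is zero. Thus $W$ has signature zero and vanishing decomposable Pontryagin numbers, so $\rho(\Sigma_E)=0$.

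For a general family, take $d$ as in Lemma 2.1. Choose a small disc about $b_0$ consisting of regular values of $\mathcal M^\circ\to B$. Let $f:B\to B$ map $d$ disjoint discs diffeomorphically onto its complement, preserving orientation, and map the rest into it. The pulled-back metric on $f^*E$ is again regular, and its moduli space is $f^*\mathcal M$. Let $W_d$ be the corresponding spin manifold. By the case already treated,
$$d\cdot\delta(E)=\delta(f^*E)=0,$$
and the signature and decomposable Pontryagin numbers of $W_d$ vanish.

The natural map $f^*\mathcal M\to\mathcal M$ extends over the handles to a map $W_d\to W$ of degree $d$, covered by a map of stable tangent bundles. Hence the decomposable Pontryagin numbers of $W$ vanish.

Finally, close up $\mathcal M$ with the fiberwise cone on $E$, which does not change the signature. The corresponding closed topological manifold for $f^*E$ is a fiber sum of $d$ copies of this one. Novikov additivity gives $d\cdot\operatorname{sign}W=\operatorname{sign}W_d=0$. Thus $\rho(\Sigma_E)=0$. ∎

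## 9 Applications

### 9.1 Exotic spheres

*Proof of Corollary 1.2.* The invariant $\rho$ is injective on $bP_{4m}$, and the $\alpha$-invariant vanishes on spin boundaries. This gives the first assertion. The second follows because $\Theta_7=bP_8$ and $\Theta_{11}=bP_{12}$.

The group of orientation preserving diffeomorphisms of $S^4$ is homotopy equivalent to $SO(5)\times\mathrm{Diff}_\partial(D^4)$, and $\pi_2SO(5)=0$. So every smooth $S^4$-bundle over $S^3$ is a family of 4-spheres in our sense, and its total space is $(S^3\times S^4)\,\#\,\Sigma_E$ with $\Sigma_E$ standard. ∎

Together with [Ce] and [Ha], this determines the Gromoll filtration in dimension seven. In the notation of [CSS],
$$\Gamma^7_2=\mathbb Z/28,\qquad\Gamma^7_3=\Gamma^7_4=0 .$$

### 9.2 The Morlet map

*Proof of Corollary 1.3.* By Theorem 1.1, the class $p_2$ vanishes on the image of $\pi_3B\mathrm{Diff}_\partial(D^4)$ in $\pi_8B\mathrm{Top}(4)\otimes\mathbb Q$. It suffices to show that it does not vanish on the whole group.

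The map $\mathrm{Top}(4)/O(4)\to\mathrm{Top}/O$ is 5-connected [FQ, Theorem 8.7A]. Hence the simply connected space $B\mathrm{STop}(4)$ is rationally 3-connected, and its rational cohomology in degree four is spanned by $e$ and $p_1$. For such a space, a class of degree eight which vanishes on $\pi_8$ is a sum of products of classes of degree four. If $p_2$ vanished on $\pi_8$, it would therefore be a polynomial in $e$ and $p_1$. This contradicts the theorem of Galatius and Randal-Williams [GR] that $e,p_1,p_2,\dots$ are algebraically independent in $H^*(B\mathrm{STop}(4);\mathbb Q)$. ∎
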